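\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Topological Concordance of Links in Homology Spheres Via Families of Colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there are links in integral homology 3-spheres which are not topologically concordant to any link in $S^3$, even in a rational homology cobordism. Examples include a 2-component link in the Poincar\'e sphere, and the link of singular fibres of every Seifert homology sphere other than $S^3$. The obstruction comes from following an algebraic curve of $\SU$-colourings away from the trivial colouring. It also shows that Levine's algebraic closure of the free group of rank two does not map onto its homology localisation.
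\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification:} {\it 57K10, 57N70 (primary), 57K12, 14P10 (secondary).}

\section{Introduction}

Two links $L\subset Y$ and $L'\subset Y'$ in integral homology 3-spheres are concordant if they cobound disjoint annuli in a homology cobordism from $Y$ to $Y'$. Is every link in a homology sphere concordant to a link in $S^3$? In the smooth category the answer is no, already for knots in the boundary of a contractible manifold. This was proved by A.~Levine \cite{AL} and strengthened in \cite{HLL,Zh}. These proofs use Heegaard Floer homology, and do not apply to locally flat annuli in topological cobordisms.

In the topological category the evidence has pointed the other way. Every homology sphere bounds a contractible topological 4-manifold \cite{Fr}. Davis proved that every knot in a homology sphere is equivalent to a knot in $S^3$ modulo any term of the solvable filtration \cite{D1}. He then proved the corresponding statement for the Whitney tower filtration, for both knots and links \cite{D2}, and offered it as evidence for a positive answer. We know of no earlier topological counterexample, with any number of components.

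In this article we show that the answer for links is negative. We construct links $L_k\subset Y_k$, for $k\geq 1$, with the following properties (Theorem \ref{white}):
\begin{enumerate}
\item $L_k$ has two components and linking number zero, and $Y_1$ is the Poincar\'e sphere.
\item $L_k$ is not topologically concordant to any link in $S^3$, even in a rational homology cobordism.
\item The $L_k$ are pairwise non-concordant.
\end{enumerate}
Adding split unknots gives links with the second property and any larger number of components. That property also holds for the link of singular fibres of any Seifert homology sphere other than $S^3$ (Theorem \ref{seif}). By \cite{D2}, it cannot be detected at any finite stage of the Whitney tower filtration. We do not settle the case of knots.

The obstruction is group theoretic, and has an algebraic consequence. There are two localisations of groups in use in link concordance: J.~Levine's algebraic closure \cite{L1}, which involves a normal generation condition, and the homology localisation \cite{Cha}, which does not. We prove that, for the free group of rank two, the natural map from the first to the second is not onto (Theorem \ref{closure}). As far as we know, this was also open.

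One step of the method resembles the way Kauffman and Faria Martins \cite{KFM} colour welded virtual links. They label each arc by a pair $(X,e)$, with $X$ in a group $G$ and $e$ in a $G$-module $E$. Once the labels in $G$ are fixed, those in $E$ solve a linear system of Alexander type. They also compare closed links with arcs, for which the closing relations are absent. We do not use their numerical invariant, but both devices have analogues here, with $G=\SU$ and $E$ its Lie algebra. The labels in $E$ are then infinitesimal deformations of the labels in $G$. After the closing relations are discarded, the linear system is square and invertible at the trivial colouring. This makes the colourings close to the trivial one invariant under concordance.

The main step is to pass from this local statement to a global one. A short path of colourings of $L$ is carried by a concordance to a short path of colourings of $L'$. The latter lies on a real algebraic curve, along which it can be continued, although the continuation need not extend over the concordance. The continued path is an interval, and so has a second end. For our examples, if the meridians of $L'$ normally generate its group, there is nowhere for that end to be.

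Several ingredients have precedents. Theorem \ref{local} is a form of Stallings' theorem \cite{St}, in the spirit of \cite{GM,L1,L2}. Lemma \ref{open} is a special case of the description of orbit spaces in \cite{PS}. Following arcs of $\SU$-representations until they become abelian is familiar from Casson--Lin theory \cite{Lin}. Real algebraic sets of representations were applied to \emph{ribbon} concordance by Gordon \cite{Go} and Agol \cite{Ag}. In that setting every representation of the smaller knot's group extends over the concordance, by \cite{GR}; no such statement is available here.

\section{An Obstruction to Concordance}

\subsection{Marked groups}

A homomorphism of finitely presented groups is \emph{rationally 2-connected} if it induces an isomorphism on $H_1(-;\Q)$ and a surjection on $H_2(-;\Q)$.

\begin{Definition}
A marked group is a finitely presented group $\pi$, with a family of marked elements $(g_\alpha)_{\alpha\in I}$, such that $H_1(\pi;\Z)$ is free abelian and is generated by the classes of the $g_\alpha$. Finitely many of the marked elements, indexed by $I_0\subset I$, are called meridians. The marked group is \emph{meridional} if its meridians normally generate it.

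Two marked groups $\pi$ and $\pi'$, with the same $I$ and $I_0$, are \emph{related} if there are a finitely presented group $\Gamma$ and rationally 2-connected homomorphisms $f\colon\pi\to\Gamma$ and $f'\colon\pi'\to\Gamma$, such that $f(g_\alpha)$ is conjugate to $f'(g'_\alpha)$ for each $\alpha$.
\end{Definition}

In this situation $H_1(\pi;\Z)$ and $H_1(\pi';\Z)$ embed in $H_1(\Gamma;\Q)$ with the same image. Hence there is an isomorphism
\begin{equation}\label{hone}
H_1(\pi;\Z)\cong H_1(\pi';\Z),\qquad [g_\alpha]\mapsto[g'_\alpha].
\end{equation}

\subsubsection{The marked group of a link}

Links are ordered and oriented. Let $L$ be a link in an integral homology sphere. For the $i$-th component, choose a meridian $m_i$ and a preferred longitude $l_i$ which generate a peripheral subgroup. We mark the group of the exterior by all the elements $m_i^ul_i^v$, where $u,v\in\Z$. The meridians are the $m_i$. A welded virtual link has a marked group in the same way, given by its Wirtinger presentation. The marked group of a link in $S^3$, or of any welded virtual link, is meridional.

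From now on, a \emph{concordance} from $L\subset Y$ to $L'\subset Y'$ is a union of disjoint, locally flat, properly embedded annuli, joining corresponding components, in a compact oriented topological cobordism $W$ with $H_*(W,Y;\Q)=H_*(W,Y';\Q)=0$. This includes concordances in integral homology cobordisms.

\begin{Lemma}\label{conc}
Concordant links have related marked groups.
\end{Lemma}

\begin{proof}
The annuli have normal bundles \cite[Section 9.3]{FQ}. Let $Z$ be their exterior, and let $Z_0$ and $Z_1$ be the exteriors of $L$ and $L'$. The group $\Gamma=\pi_1(Z)$ is finitely presented, since $Z$ is a compact manifold. The Mayer--Vietoris sequence gives $H_*(Z,Z_j;\Q)=0$ for $j=0,1$. As $H_2(Z;\Q)$ surjects onto $H_2(\Gamma;\Q)$, both maps $\pi_1(Z_j)\to\Gamma$ are rationally 2-connected.

Each annulus contributes a copy of $T^2\times[0,1]$ to $\partial Z$. This identifies the two peripheral subgroups up to conjugacy in $\Gamma$, and takes $m_i$ to $m_i'$. The meridians form a basis of $H_1(Z;\Q)$, and the preferred longitude is the longitude whose $m_i$-coordinate is zero. Thus $l_i$ is taken to $l_i'$.
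\end{proof}

\subsection{Colourings}

We regard $\SU$ as the group of unit quaternions, so that $\tr X=2\re X$. A \emph{colouring} of a finitely presented group $\pi$ is a homomorphism $\pi\to\SU$. The colourings form a compact real algebraic set $R(\pi)$. A colouring is \emph{abelian} if its image is. Two colourings, of the same marked group or of two related ones, \emph{match} if they have the same trace on each pair of corresponding marked elements. By (\ref{hone}), if $\pi$ and $\pi'$ are related then every abelian colouring of $\pi'$ matches an abelian colouring of $\pi$.

Let $E=\R^3$ be the space of imaginary quaternions, on which $\SU$ acts by conjugation. Apart from being infinite, $(E,\SU)$ is an automorphic crossed module of the kind used in \cite{KFM}. Label the generators of $\pi$ by pairs $(X,e)$, and impose the relations of $\pi$ in $E\rtimes\SU$. The labels $X$ form a colouring, and the linear equations on the labels $e$ are the derivative of the equations defining $R(\pi)$.

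\subsubsection{Colourings close to the trivial one}

In the next proof, the group $B_0$ plays the part of the group of an arc. It has just enough relations to determine the labels in $E$. The closing relations then turn out to hold automatically.

\begin{Theorem}\label{local}
Let $f\colon A\to B$ be rationally 2-connected. Then $f^*\colon R(B)\to R(A)$ restricts to a homeomorphism between two open, semialgebraic, conjugation invariant neighbourhoods of the trivial colourings.
\end{Theorem}

\begin{proof}
Let $a_1,\dots,a_r$ generate $A$, and let $x_1,\dots,x_s$ generate $B$. Since $f$ is onto on $H_1(-;\Q)$, there are an integer $d\geq1$ and words $W_j(a,x)$, with exponent sum zero in every $x_k$, such that $x_j^d=W_j(f(a),x)$ in $B$. Put
$$B_0=\langle A,\ x_1,\dots,x_s \mid x_j^d=W_j(a,x),\ j=1,\dots,s\rangle .$$

Consider the equations $x_j^d=W_j(a,x)$ in $\SU$. At $a=x=1$, the equations on the labels in $E$ say that $d$ times the label of $x_j$ is a linear combination of the labels of the $a_i$. Therefore the implicit function theorem applies. For every sufficiently small $\eta>0$ there is $\delta\in(0,\eta)$ with the following property: whenever $|a_i-1|<\delta$ for all $i$, there is exactly one solution with $|x_j-1|<\eta$ for all $j$, and it depends continuously on $a$. So restriction is a homeomorphism from
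$$U_0=\{\sigma\in R(B_0)\colon |\sigma(a_i)-1|<\delta,\ |\sigma(x_j)-1|<\eta \textrm{ for all } i,j\}$$
onto $\{\sigma\in R(A)\colon|\sigma(a_i)-1|<\delta \textrm{ for all } i\}$. It remains to show that, for small $\eta$, each $\sigma\in U_0$ kills the kernel $N$ of the surjection $B_0\to B$.

The map $A\to B_0$ is an isomorphism on $H_1(-;\Q)$, so $B_0\to B$ is rationally 2-connected. The exact sequence \cite{St}
$$H_2(B_0;\Q)\to H_2(B;\Q)\to (N/[N,B_0])\otimes\Q\to H_1(B_0;\Q)\to H_1(B;\Q)$$
shows that $N/[N,B_0]$ is a torsion group. As $B$ is finitely presented, $N$ is normally generated by finitely many elements $z_i$. Hence there is $n\geq 1$ such that each $z_i^n$ is a product of conjugates of commutators $[z_j,h]^{\pm1}$, with $h\in B_0$. Fix such expressions.

For unit quaternions $p$ and $q$ we have
$$|pq-1|\leq|p-1|+|q-1|,\qquad |[p,q]-1|\leq2\,|p-1|\,|q-1|.$$
Let $\sigma\in U_0$ and $\zeta=\max_i|\sigma(z_i)-1|$. These inequalities give $|\sigma(z_i)^n-1|\leq C\eta\zeta$, for a constant $C$ depending only on the fixed expressions. If $\eta$ is small, then $\sigma(z_i)$ is so close to $1$ that $|\sigma(z_i)-1|\leq|\sigma(z_i)^n-1|$. Thus $\zeta\leq C\eta\zeta$, and $\zeta=0$ once $C\eta<1$.
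\end{proof}

Suppose that $\pi$ and $\pi'$ are related. Applying Theorem \ref{local} to $f$ and to $f'$, and intersecting the two neighbourhoods in $R(\Gamma)$, we obtain a homeomorphism
\begin{equation}\label{theta}
\Theta\colon U\to U'
\end{equation}
between open invariant neighbourhoods of the trivial colourings in $R(\pi)$ and $R(\pi')$. It is semialgebraic, it commutes with conjugation, and $\Theta(\tau)$ matches $\tau$.

\subsubsection{Colourings up to conjugation}

Let $\pi$ be finitely presented, with generators $x_1,\dots,x_r$. For $\sigma\in R(\pi)$, write $\sigma(x_i)=c_i+v_i$, where $c_i\in\R$ and $v_i\in E$. Let $\chi(\sigma)\in\R^N$ be the list of all the numbers
$$c_i,\qquad s_{ij}=v_i\cdot v_j,\qquad d_{ijk}=\det(v_i,v_j,v_k).$$
By the first fundamental theorem of invariant theory for $\mathrm{SO}(3)$ \cite{We}, each function $\sigma\mapsto\tr\sigma(g)$ is a polynomial in $\chi(\sigma)$. Two colourings are conjugate exactly when they have the same value of $\chi$. In particular, a pair of unit quaternions is determined up to conjugation by the traces of its two members and of their product.

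Let $X(\pi)=\chi(R(\pi))$, a compact set, and let $\overline{X}(\pi)$ be its Zariski closure in $\R^N$.

\begin{Lemma}\label{open}
If $\sigma$ is not abelian, then $X(\pi)$ contains a neighbourhood of $\chi(\sigma)$ in $\overline{X}(\pi)$, for the Euclidean topology.
\end{Lemma}

\begin{proof}
After renumbering, $v_1$ and $v_2$ are linearly independent. Put $\Delta=s_{11}s_{22}-s_{12}^2$. Let $V$ be the open subset of $\overline{X}(\pi)$ where $s_{11}>0$ and $\Delta>0$. It contains $\chi(\sigma)$. We show that $V\subset X(\pi)$.

Given $p\in V$, choose $u_1,u_2\in E$ with $u_i\cdot u_j=s_{ij}$ for $i,j\leq 2$, and put $u_3=u_1\times u_2$. Let $q_i$ be the quaternion with real part $c_i$ whose imaginary part has inner products $s_{i1},s_{i2},d_{12i}$ with $u_1,u_2,u_3$. In the basis $1,u_1,u_2,u_3$, the coordinates of $q_i$ are polynomials in $p$ divided by $\Delta$. The entries of the multiplication table of this basis are polynomials in $p$. Consider the equations
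$$\chi(q_1,\dots,q_r)=p,\qquad |q_i|^2=1,\qquad \re w(q_1,\dots,q_r)=1,$$
where $w$ runs over the relators of $\pi$, and inverses are read as quaternionic conjugates. After multiplication by a power of $\Delta$, each of them is a polynomial equation in $p$.

If $p=\chi(\theta)$ lies in $V$, then $(q_i)$ is conjugate to $(\theta(x_i))$, so these equations hold. At every other point of $X(\pi)$ we have $\Delta=0$. After one more multiplication by $\Delta$, the equations therefore hold on $X(\pi)$, and so on $\overline{X}(\pi)$. Thus they hold on $V$. They say that $x_i\mapsto q_i$ is a colouring whose image under $\chi$ is $p$.
\end{proof}

\subsection{The obstruction}

\begin{Definition}[Obstructing Path]\label{path}
An obstructing path for a marked group $\pi$ is a continuous semialgebraic path $(\tau_t)_{t\in[0,1]}$ in $R(\pi)$, real analytic on $(0,1)$, such that:
\begin{enumerate}
\item $\tau_0$ is the trivial colouring.
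\item For $0<t\leq1$, no abelian colouring of $\pi$ matches $\tau_t$.
\item There is a neighbourhood of the trivial colouring in which, for all small $t>0$, every colouring matching $\tau_t$ is conjugate to $\tau_t$.
\item $\tau_1$ sends every meridian to $\pm1$.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{main}
A marked group which has an obstructing path is not related to any meridional marked group. In particular, a link whose marked group has an obstructing path is not concordant to any link in $S^3$.
\end{Theorem}

\begin{proof}
Suppose that $\pi$ has an obstructing path, and is related to a meridional marked group $\pi'$. By condition 2 and (\ref{hone}),
\begin{equation}\label{nonab}
\textrm{no abelian colouring of $\pi'$ matches $\tau_t$, for $0<t\leq1$.}
\end{equation}
Write $X=X(\pi')$ and $\overline X=\overline{X}(\pi')$.

\medskip
\noindent{\it The curve.} For small $t$, put $\sigma_t=\Theta(\tau_t)$, with $\Theta$ as in (\ref{theta}). This is a semialgebraic path in $R(\pi')$, and $\sigma_t$ matches $\tau_t$. On a small interval $(0,\epsilon)$, the coordinates of $\chi(\sigma_t)$ are therefore analytic functions which are algebraic over $\R(t)$; see \cite[Chapters 2 and 8]{BCR}. Together with $t$, they generate a field $K$ of transcendence degree one over $\R$.

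Let $D$ be the set of real points of the smooth projective curve with function field $K$. It is a compact real analytic 1-manifold. We regard $t$ and the coordinates of $\chi$ as meromorphic functions on $D$. Since they generate $K$, the map $(t,\chi)$ is birational onto its image. This has two consequences. First, $(t,\chi)$ is injective outside a finite subset of $D$. Second, after shrinking $\epsilon$, there is a continuous map $\gamma\colon(0,\epsilon)\to D$ with
$$t(\gamma(s))=s,\qquad \chi(\gamma(s))=\chi(\sigma_s).$$
A polynomial which vanishes on $X$ vanishes at every $\chi(\sigma_s)$, and so gives the zero element of $K$. Hence $\chi(q)\in\overline X$ at each $q\in D$ where $\chi$ is finite.

Let $J$ be the connected component of $\{q\in D\colon0<t(q)<1\}$ which contains the image of $\gamma$. It is not compact, since $t\to0$ along $\gamma$. So $J$ is an open interval, and the image of $\gamma$ is a neighbourhood of one of its two ends. At the other end, $t$ tends to $0$ or to $1$.

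\medskip
\noindent{\it Every point of $J$ comes from a colouring.} Choose polynomials $P_\alpha$ with $\tr\sigma(g'_\alpha)=P_\alpha(\chi(\sigma))$ for $\sigma\in R(\pi')$. The function
$$q\longmapsto P_\alpha(\chi(q))-\tr\tau_{t(q)}(g_\alpha)$$
is meromorphic on $J$ and vanishes along $\gamma$, so it vanishes identically. Thus, if $q\in J$ and $\chi(q)=\chi(\sigma)$ for a colouring $\sigma$ of $\pi'$, then $\sigma$ matches $\tau_{t(q)}$.

Let $\Omega$ be the set of $q\in J$ at which $\chi$ is finite and $\chi(q)\in X$. It is non-empty. It is closed in $J$, because $X$ is compact. If $q\in\Omega$, then the corresponding colouring is not abelian, by (\ref{nonab}). Lemma \ref{open} now shows that $\Omega$ is open. Hence $\Omega=J$.

\medskip
\noindent{\it The second end.} Take a sequence $q_n\in J$ tending to the second end, and put $t_n=t(q_n)$. Choose colourings $\rho_n$ of $\pi'$ with $\chi(\rho_n)=\chi(q_n)$, so that $\rho_n$ matches $\tau_{t_n}$. Passing to a subsequence, we can suppose that $\rho_n$ converges to a colouring $\rho$.

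Suppose that $t_n\to1$. Then $\rho$ matches $\tau_1$. By condition 4, it sends every meridian to an element of trace $\pm2$, that is, to $\pm1$. Since $\pi'$ is meridional, the image of $\rho$ lies in $\{\pm1\}$. This contradicts (\ref{nonab}).

Suppose that $t_n\to0$. Then $\rho$ kills the meridians, and so it is trivial. For large $n$, the colouring $\Theta^{-1}(\rho_n)$ is therefore defined. It matches $\tau_{t_n}$, and it tends to the trivial colouring. By condition 3, it is conjugate to $\tau_{t_n}$ for large $n$. Thus $\rho_n$ is conjugate to $\sigma_{t_n}$, and $(t,\chi)$ takes the same value at $q_n$ and at $\gamma(t_n)$. For large $n$ these points are distinct, since they tend to different ends of $J$. This contradicts the injectivity of $(t,\chi)$ outside a finite set.

Both cases are impossible, which proves the first assertion. The second follows from Lemma \ref{conc}.
\end{proof}

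Note that the theorem excludes the marked groups of all welded virtual links, and not only those of classical links.

\section{Examples}

\subsection{The singular fibres of a Seifert homology sphere}\label{fibres}

Let $X_1,X_2\in\SU$ be two elements which do not commute. We can write $X_i=(1+u_i)(1-u_i)^{-1}$, where $u_1,u_2\in E$ are linearly independent. Put
\begin{equation}\label{cayley}
X_i(t)=(1+tu_i)(1-tu_i)^{-1},\qquad 0\leq t\leq 1.
\end{equation}
This is a rational path from $(1,1)$ to $(X_1,X_2)$. For $t>0$, the elements $X_1(t)$ and $X_2(t)$ do not commute.

A Seifert homology sphere other than $S^3$ has the form $\Sigma(a_1,\dots,a_n)$, where $n\geq3$ and the $a_i\geq2$ are pairwise coprime.

\begin{Theorem}\label{seif}
The link formed by the $n$ singular fibres of $\Sigma(a_1,\dots,a_n)$ is not concordant to any link in $S^3$.
\end{Theorem}

\begin{proof}
The exterior is the product of a planar surface and a circle, with group
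$$\pi=\langle x_1,\dots,x_n,h\mid h \textrm{ central},\ x_1\cdots x_n=1\rangle .$$
The peripheral subgroups are $\langle x_i,h\rangle$, and the meridians are $x_i^{a_i}h^{b_i}$, for certain integers $b_i$.

For $i=1,2,3$, put $\theta_i=\pi\lfloor a_i/2\rfloor/a_i$, an angle between $\pi/3$ and $\pi/2$. Then $|\theta_1-\theta_2|<\theta_3<\theta_1+\theta_2\leq\pi$. By varying the angle between their axes, we find non-commuting $X_1,X_2\in\SU$ with
$$\re X_1=\cos\theta_1,\qquad \re X_2=\cos\theta_2,\qquad \re (X_1X_2)=\cos\theta_3.$$
Each of $X_1^{a_1}$, $X_2^{a_2}$ and $(X_1X_2)^{a_3}$ equals $\pm1$. Using (\ref{cayley}), define $\tau_t$ by
$$x_1\mapsto X_1(t),\qquad x_2\mapsto X_2(t),\qquad x_3\mapsto (X_1(t)X_2(t))^{-1},$$
and by sending $h$, and each $x_j$ with $j\geq4$, to $1$.

Conditions 1 and 4 of Definition \ref{path} hold. A colouring which matches $\tau_t$ kills $h$ and each $x_j$ with $j\geq4$. It has the same traces as $\tau_t$ on $x_1$, $x_2$ and $x_1x_2$, so it is conjugate to $\tau_t$. This gives conditions 2 and 3, and Theorem \ref{main} applies.
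\end{proof}

Some of these homology spheres, for instance $\Sigma(2,5,7)$, bound smooth contractible 4-manifolds \cite{AK}.

\subsection{Surgeries on the Whitehead Link}\label{wl}

The Whitehead Link is the 2-bridge link of type $(8,3)$. Its 2-bridge diagram (see \cite[Chapter 12]{BZ}) gives the presentation
$$\pi=\langle a,b\mid aw=wa\rangle,\qquad w=bab^{-1}a^{-1}b^{-1}ab .$$
Let $w'$ be the word obtained from $w$ by exchanging $a$ and $b$. The two components have meridians $a$ and $b$, and preferred longitudes $l=wa^{-1}$ and $l'=w'b^{-1}$. Both longitudes lie in the commutator subgroup.

For $k\geq1$, let $Y_k$ be obtained from the exterior by Dehn filling along $al^k$ and $b(l')^k$. It is an integral homology sphere. Let $L_k\subset Y_k$ consist of the cores of the two solid tori. This link has group $\pi$, meridians $al^k$ and $b(l')^k$, longitudes $l$ and $l'$, and linking number zero. Note that $a$ and $b$ are still marked elements.

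\subsubsection{A curve of colourings}

In this calculation $a$ and $b$ stand for unit quaternions with $\tr a=\tr b=x$ and $\tr ab=z$. Then $\tr ab^{-1}=x^2-z$. We use the identities $g^2=(\tr g)g-1$ and $ghg=(\tr gh)g-h^{-1}$. Putting $\kappa=(z-1)(x^2-z-1)$, we find successively:
\begin{align}
b^{-1}a^{-1}b^{-1}&=zb^{-1}-a,\notag\\
ab^{-1}a^{-1}b^{-1}a&=\kappa a-zb+x,\notag\\
w&=\kappa a+\big(x^2(z-1)^2-z^3+2z\big)b+x(z-1-\kappa).\label{w}
\end{align}
If $a$ and $b$ do not commute, it follows that $aw=wa$ exactly when $x^2=H(z)$, where
$$H(z)=\frac{z(z^2-2)}{(z-1)^2}=z+2-\frac{2-z}{(z-1)^2}.$$
(The coefficient of $b$ in (\ref{w}) does not vanish at $z=1$.)

Let $\varphi=(1+\sqrt5)/2$. For $\varphi\leq z\leq2$, put $x=\sqrt{H(z)}>0$, and define
$$\tau^z(a)=\frac12\left(x+\sqrt{2-z}\;\mathbf{i}+\frac{\sqrt{2-z}}{z-1}\;\mathbf{j}\right),\qquad
\tau^z(b)=\frac12\left(x+\sqrt{2-z}\;\mathbf{i}-\frac{\sqrt{2-z}}{z-1}\;\mathbf{j}\right).$$
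These are unit quaternions of trace $x$, whose product has trace $z$. So $\tau^z$ is a colouring of $\pi$, and $\tau^2$ is trivial. Conjugation by $\mathbf i$ exchanges $\tau^z(a)$ and $\tau^z(b)$, and hence also $\tau^z(l)$ and $\tau^z(l')$. Equation (\ref{w}) gives
\begin{equation}\label{long}
\tau^z(l)=\frac{z^2-z-1}{z-1}+\frac{x(2-z)}{z-1}\;\tau^z(a)^{-1}.
\end{equation}

For $z<2$, write $\tau^z(a)=\cos\alpha+u\sin\alpha$, where $u$ is a unit vector in $E$ and $0<\alpha<\pi/2$. By (\ref{long}) we have $\tau^z(l)=\cos\beta-u\sin\beta$, where
$$0<\beta<\pi,\qquad \sin\beta=\frac{x(2-z)}{z-1}\sin\alpha .$$
The angles $\alpha$ and $\beta$ are continuous functions of $z$. As $z\to2$, both tend to $0$, and so does $\beta/\alpha$. At $z=\varphi$ we have $x=\varphi$, and (\ref{long}) reads $\tau^\varphi(l)=\tau^\varphi(a)^{-1}$. Thus $\alpha=\beta$ there, and
\begin{equation}\label{ico}
\tau^\varphi(w)=\tau^\varphi(w')=1 .
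\end{equation}

The calculation also gives a uniqueness statement:
\begin{itemize}
\item[(U)] A non-abelian colouring $\theta$, sufficiently close to the trivial one and with $\tr\theta(a)=\tr\theta(b)$, is conjugate to $\tau^z$, where $z=\tr\theta(ab)<2$.
\end{itemize}
Indeed, the common trace of $\theta(a)$ and $\theta(b)$ is positive and has square $H(z)$, and the three traces determine $\theta$ up to conjugation. The value $z=2$ would make $\theta$ trivial.

\subsubsection{The links $L_k$}

\begin{Theorem}\label{white}
No $L_k$ is concordant to a link in $S^3$. If $j\neq k$, then $L_j$ is not concordant to $L_k$. The manifold $Y_1$ is the Poincar\'e sphere, up to orientation.
\end{Theorem}

\begin{proof}
The function $\alpha-k\beta$ is positive for $z<2$ close to $2$, and is at most $0$ at $z=\varphi$. Choose $z_k\in[\varphi,2)$ at which it vanishes, and put $\tau_t=\tau^{\,2-t(2-z_k)}$. This path is continuous and semialgebraic, it is analytic on $(0,1)$, and $\tau_0$ is trivial. The colouring $\tau_1$ kills $al^k$, and by symmetry it kills $b(l')^k$. An abelian colouring kills $l$, whereas $\tau_t(l)\neq1$ for $t>0$. So conditions 1, 2 and 4 of Definition \ref{path} hold.

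For condition 3, let $\theta$ be close to the trivial colouring and match $\tau^z$, where $z<2$ is close to $2$. Then $\theta$ is not abelian, and $\tr\theta(a)=\tr\theta(b)$. By (U), it is conjugate to some $\tau^{z'}$ with $z'$ close to $2$, and $H(z')=H(z)$. Since $H'(2)=2\neq0$, we have $z'=z$. Theorem \ref{main} now gives the first assertion.

Suppose that $L_k$ is concordant to $L_j$. Use (\ref{theta}) to carry $\tau^z$, for $z<2$ close to $2$, from the marked group of $L_k$ to a colouring $\theta$ of the marked group of $L_j$. Since $a=(al^j)l^{-j}$, and similarly for $b$, matching gives
$$\tr\theta(l)=2\cos\beta(z),\qquad \tr\theta(a)=\tr\theta(b)=2\cos\big(\alpha(z)-(k-j)\beta(z)\big).$$
By (U), $\theta$ is conjugate to some $\tau^{z'}$ with $z'$ close to $2$, and $\beta(z')=\beta(z)$. The function $\cos\beta$ is semialgebraic, is less than $1$, and tends to $1$ as $z\to2$. It is therefore strictly monotone near $z=2$, so $z'=z$. Thus $\cos\alpha=\cos(\alpha-(k-j)\beta)$. Since $\alpha\to 0$ and $\beta/\alpha\to0$, with $\beta>0$, this forces $j=k$.

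Finally, blowing down one component shows that $Y_1$ is a $\pm1$ surgery on a trefoil or on the figure-eight knot. So it is $\Sigma(2,3,5)$ or $\Sigma(2,3,7)$, up to orientation. By (\ref{ico}), $\tau^\varphi$ is a colouring of $\pi_1(Y_1)$. It has traces $0$, $1$ and $\varphi$ on $ab^{-2}$, $ab^{-1}$ and $b$. Its image in $\mathrm{SO}(3)$ is therefore a non-trivial quotient of the $(2,3,5)$ triangle group, namely $A_5$. This is not a quotient of $\pi_1(\Sigma(2,3,7))$, as it has trivial centre and no element of order $7$.
\end{proof}

\subsection{A final example: algebraic closures}

Call a homomorphism \emph{2-connected} if it is an isomorphism on $H_1(-;\Z)$ and a surjection on $H_2(-;\Z)$. For a finitely presented group $F$, we use the following two facts.
\begin{enumerate}
\item Levine's algebraic closure $\widehat F$ is the direct limit of a sequence $F=F_0\to F_1\to\cdots$ of finitely presented groups, such that each map $F\to F_i$ is 2-connected and its image normally generates $F_i$; see \cite{L1}.
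\item The homology localisation $\overline F$ is the direct limit of a sequence of finitely presented groups which starts at $F$ and consists of 2-connected maps. The functor $F\mapsto\overline F$ turns 2-connected maps between finitely presented groups into isomorphisms; see \cite{Cha}.
\end{enumerate}
The maps $F_i\to\overline{F_i}\cong\overline F$ give a natural homomorphism $\widehat F\to\overline F$.

\begin{Theorem}\label{closure}
If $F$ is free of rank two, then $\widehat F\to\overline F$ is not surjective.
\end{Theorem}

\begin{proof}
Let $F$ be free on $x_1,x_2$, and let $P$ be free on $a,b$. With $w$ and $w'$ as in subsection \ref{wl}, the map $F\to P$ given by $x_1\mapsto w$ and $x_2\mapsto w'$ is 2-connected. It identifies $\overline F$ with $\overline P$. Write $\overline P=\varinjlim P_j$, as in the second fact.

Suppose that $a,b\in\overline P$ are the images of elements $a',b'\in F_i$, for some $i$. As $F_i$ is finitely presented, the map $F_i\to\overline P$ factors through some $P_j$. Increasing $j$, we can suppose that it sends $x_1,x_2,a',b'$ to $w,w',a,b$ in $P_j$. The map $F_i\to P_j$ is 2-connected, because $F\to F_i$ and $F\to P_j$ are.

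Mark $P$ by $(w,w',a,b,ab)$, and mark $F_i$ by $(x_1,x_2,a',b',a'b')$. In each case the first two elements are the meridians. These marked groups are related, and $F_i$ is meridional.

Now apply (\ref{cayley}) to $X_1=\tau^\varphi(a)$ and $X_2=\tau^\varphi(b)$. This gives a path $\tau_t$ of colourings of $P$, starting at the trivial one, and $\tau_1$ kills the meridians by (\ref{ico}). Any colouring which matches $\tau_t$ is conjugate to it, and so is non-abelian when $t>0$. Thus $\tau_t$ is an obstructing path, contrary to Theorem \ref{main}.
\end{proof}

For a knot, the abelianisation map of its group is 2-connected. By Theorem \ref{local}, all colourings close to the trivial one are then abelian, so no obstructing path exists. Two components are therefore the fewest to which this method applies.

\begin{Problem}
Is every knot in a homology sphere topologically concordant to a knot in $S^3$?
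\end{Problem}

\begin{Problem}
Does every homology sphere other than $S^3$ contain a link which is not topologically concordant to any link in $S^3$?
\end{Problem}

\end{document}
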